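\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{asmp}{Assumption}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\prob}{\mathsf{P}}
\newcommand{\nm}{\mathsf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\LL}{\mathcal{L}}

\title{The exact minimax risk of sparse linear regression\\ for a fixed Gaussian design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the minimax risk for estimating a $k$-sparse vector of $p$ regression coefficients from $n$ observations, when the design matrix is drawn once from the Gaussian ensemble and then held fixed. Suppose that $k/p\to0$ and $2k\log(p/k)/n\to c>0$. In this regime the risk has been known only up to unspecified constants. For every $c\le1$ we prove that it converges to $\sigma^2(1-x)/x^2$, where $x\in(0,1)$ solves $x-2\log x=1+c$. The lower bound comes from a prior that adapts to the design by favoring sets of predictors that nearly cancel. We also show that this formula fails for large $c$. When $k$ is subpolynomial in $p$, the risk is then $\{1+o(1)\}\sigma^2e^{2c+1}/16$ as $c\to\infty$.
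\end{abstract}

\section{Introduction}
\label{s:intro}

Suppose we observe
\[ Y=X\beta+\sigma z, \]
where $X$ is a known $n\times p$ matrix, $z\sim\nm(0,I_n)$, and $\beta\in\RR^p$ has at most $k$ nonzero entries. A basic question is how accurately $\beta$ can be estimated in the worst case. The benchmark design has independent $\nm(0,1)$ entries. We ask for the exact minimax risk of one typical matrix of this kind, at the smallest order of sample size for which that risk stays bounded, namely $n\asymp k\log(p/k)$.

Much is known up to constants. Under conditions on the sparse eigenvalues of $X$, the minimax rate is $\sigma^2k\log(p/k)/n$; see \citet{ye}, \citet{rwy} and \citet{blt}. \citet{cd} show that no matrix with the same normalization has a better rate. \citet{verzelen} finds that the fixed-design risk grows exponentially in $k\log(p/k)/n$ once this ratio is large, but does not identify the exponent. Sharp constants are available when the ratio tends to zero. In that case \citet{su} and \citet{ggwm} obtain $2\sigma^2k\log(p/k)/n$ for Gaussian designs, with the risk averaged over the design. When $n\asymp k\log(p/k)$, \citet{rxz} establish a sharp all-or-nothing transition for a binary signal drawn independently of $X$. To our knowledge, the fixed-design minimax risk has not been determined at any positive limit of $k\log(p/k)/n$.

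The difficulty is that the worst $\beta$ may depend on $X$. When $n\asymp k\log(p/k)$, some sets of $k$ columns are substantially collinear, and both bounds have to account for them exactly. We solve the problem whenever $n\ge\{2+o(1)\}k\log(p/k)$. This is the whole range in which $\ell_1$ minimization recovers a given sparse vector from noiseless data \citep{dt}. For smaller $n$ we give bounds that match, constant included, as $k\log(p/k)/n$ grows, provided that $k$ is subpolynomial in $p$. The exact value at intermediate sample sizes remains open. Section~\ref{s:model} defines the risk and describes a design-adaptive prior, with a motivating example. Section~\ref{s:results} states the theorems, and the Appendix contains the proofs.

\section{Problem specification}
\label{s:model}

\subsection{The minimax risk}

Write $\|\beta\|_0$ for the number of nonzero entries of $\beta$, and let
\[ R(X)=\inf_{\hat\beta}\ \sup_{\|\beta\|_0\le k}\ \sigma^{-2}\,\E\|\hat\beta(Y)-\beta\|^2 . \]
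The expectation is over $z$ only, and the estimator may use $X$, $k$ and $\sigma$. There is no constraint on the size of the coefficients. By scaling, $R(X)$ does not depend on $\sigma$, so we take $\sigma=1$. Since $X$ is random, so is $R(X)$, and we look for its limit in probability.

\subsection{A design-adaptive prior}
\label{ss:prior}

Following \citet{jb}, arrange the columns in $k$ blocks of size $M=\lfloor p/k\rfloor$. A configuration $J\in\{1,\ldots,M\}^k$ picks one column from each block. Let $u_J$ be the unit vector with entries $k^{-1/2}$ at the chosen positions. For $V>0$ and $x\in(0,1]$, take $\beta=V^{1/2}u_J$, with
\begin{equation}
\label{eq:prior}
\pi_X(J)\propto\exp\Bigl\{-\frac{1-x}{2x}\,\|Xu_J\|^2\Bigr\}.
\end{equation}
The choice $x=1$ gives the uniform prior, which ignores the design. For $x<1$ the prior favors configurations whose columns partly cancel, so that $\|X\beta\|^2\approx nxV$ in place of $nV$. This hides a larger $\beta$ behind the same signal strength, at the price of leaving fewer plausible configurations.

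\subsection{A motivating example}
\label{ss:example}

The trade-off is easiest to see for $k=1$ and $n=2c^{-1}\log p$. The following calculation is only a heuristic. About $\exp[\frac n2\{c-(x-1-\log x)\}]$ columns have squared norm near $nx$. Put a coefficient $V^{1/2}$ on one of them, chosen at random. The signal-to-noise ratio is $xV$, so the column cannot be identified if the number of candidates exceeds the capacity of the Gaussian channel, that is, if
\[ \log(1+xV)<c-(x-1-\log x),\quad\text{or equivalently}\quad V<e^{c+1-x}-1/x . \]
The risk is then about $V$. At $x=1$ the bound is $e^c-1$, which corresponds to the threshold in \citet{rxz}. Maximizing over $x$ gives
\begin{equation}
\label{eq:D}
D(c)=\frac{1-x_c}{x_c^2},\quad\text{where $x_c\in(0,1)$ solves }x_c-2\log x_c=1+c .
\end{equation}
Table~\ref{tab} compares the two. They agree to first order for small $c$, since $D(c)=c+c^2+O(c^3)$, but at $c=1$ adapting the prior to the design raises the risk by about 45\%.

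\begin{table}[t]
\centering
\begin{tabular}{ccccc}
\hline
$c$ & 0.1 & 0.25 & 0.5 & 1\\
\hline
$x_c$ & 0.909 & 0.798 & 0.656 & 0.464\\
$D(c)$ & 0.110 & 0.318 & 0.801 & 2.491\\
$e^c-1$ & 0.105 & 0.284 & 0.649 & 1.718\\
\hline
\end{tabular}
\caption{The limit $D(c)$, and the value $e^c-1$ suggested by the uniform prior.}
\label{tab}
\end{table}

\section{Minimax risk properties}
\label{s:results}

\subsection{Setup and assumptions}

The entries of $X$ are independent $\nm(0,1)$ variables, $k$ and $p$ depend on $n$, and $o_P(1)$ refers to the distribution of $X$ as $n\to\infty$. The first assumption is in force throughout.

\begin{asmp}
\label{a1}
$k/p\to0$ and $2k\log(p/k)/n\to c\in(0,\infty)$.
\end{asmp}

It implies $k=o(n)$, and it allows anything from $k=1$ to $k=p^{1-o(1)}$. The second assumption is needed only for the lower bound in Theorem~\ref{t4}.

\begin{asmp}
\label{a2}
$k\to\infty$ and $\log k=o(\log p)$.
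\end{asmp}

For $t\ge0$, let $\lambda(t)\in(0,1]$ be the solution of $\lambda-1-\log\lambda=t$. This decreasing function describes the smallest sparse eigenvalues of $n^{-1}X^\top X$; see Lemma~\ref{l1}.

\subsection{General lower and upper bounds}

The first theorem makes the example rigorous for every $k$.

\begin{thm}
\label{t1}
Under Assumption~\ref{a1}, $R(X)\ge D(c)-o_P(1)$.
\end{thm}

\begin{proof}
See Appendix~\ref{p1}.
\end{proof}

The proof uses the prior \eqref{eq:prior} attached to a small perturbation of $X$. Tilting a Gaussian matrix so that it shrinks a hidden direction is the negative-spike planting of \citet{bkw}. The bound on the likelihood ratio is of the soft-covering type \citep{wyner,hayashi}, and the passage from posterior overlaps to estimation error is in the spirit of \citet{rxz} and \citet{nwz}.

The upper bound is the harder direction, because it must cover every way in which a prior could exploit the design.

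\begin{thm}
\label{t2}
Let $A,\gamma,\ell\ge1$ be constants, with $1/\lambda(t)\le Ae^{\gamma t}$ for all $t\ge0$. For $m\ge1$, set $B=B(m)=\max\{\ell,Am\}$ and
\[ G(m)=B^{1/2}\bigl\{e^{(c+1/B)/2}\,m^{(\gamma-1)/(2\gamma)}-m^{1/2}\bigr\}, \]
which is positive for $1\le m\le e^{\gamma c}$. Under Assumption~\ref{a1},
\[ R(X)\le\max_{1\le m\le e^{\gamma c}}G(m)^2+o_P(1). \]
\end{thm}

\begin{proof}
See Appendix~\ref{p2}.
\end{proof}

The proof splits an arbitrary posterior into $e^{o(n)}$ clusters. Within a cluster, $\beta$ is a fixed sparse vector plus a part that seldom uses any given coordinate. This step borrows from the spread families of \citet{alwz} and from pinning arguments such as that of \citet{montanari}. The two parts share the $k$ available coordinates, and every cluster has to explain the same $Y$. These two constraints give the bound.

\subsection{The exact risk}

The two bounds coincide when $c\le1$. This is our main result.

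\begin{thm}
\label{t3}
Under Assumption~\ref{a1} with $c\le1$, $R(X)\to D(c)$ in probability.
\end{thm}

\begin{proof}
See Appendix~\ref{p3}.
\end{proof}

Thus a typical Gaussian matrix has minimax risk $\sigma^2\{D(c)+o(1)\}$. Since $D(c)/c\to1$ as $c\to0$, this connects with the constant $2$ of \citet{su}. The estimator behind the upper bound comes from the minimax theorem, and we do not claim that it can be computed efficiently.

\subsection{Risk with very few observations}

Some restriction on $c$ in Theorem~\ref{t3} is necessary. For large $c$, it pays to spend most of the coordinates on two vectors with almost the same image under $X$, and to use the rest to hide the remaining difference.

\begin{thm}
\label{t4}
Under Assumptions~\ref{a1} and \ref{a2},
\[ R(X)\ge\frac{(1+l)^2}{l(1-l)^2}-o_P(1)\quad\text{for each $l\in(0,1)$ with}\quad c>2\log\frac2{1-l}-\frac{1+l+\log l}2 . \]
Moreover, for every $\eps>0$ and all sufficiently large $c$,
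\[ \prob\bigl\{|16e^{-2c-1}R(X)-1|\le\eps\bigr\}\to1 . \]
\end{thm}

\begin{proof}
See Appendix~\ref{p4}.
\end{proof}

This identifies both the exponent and the leading constant in the blow-up discovered by \citet{verzelen}. The exponent is twice that of $D(c)\sim e^{c+1}$. Already at $c=2.5$, the choice $l=0.05$ gives a lower bound above $24.4$, while $D(2.5)<22.2$. We have not located the value of $c$ at which \eqref{eq:D} ceases to be exact.

\appendix

\section{Technical details}

\subsection{Preliminary lemmas}

Write $\bar X=n^{-1/2}X$. Under Assumption~\ref{a1}, uniformly in $1\le j\le2k$,
\begin{equation}
\label{eq:count}
\log\binom pj\le j\log(p/k)+k=\frac n2\Bigl\{\frac{cj}k+o(1)\Bigr\}.
\end{equation}
Also, a ball of fixed radius in $\RR^j$ has a net of fixed mesh with $e^{O(k)}=e^{o(n)}$ points. The first lemma collects the properties of $X$ needed for the upper bound. Part (a) is a standard union bound; see \citet{bt} for finer results of this kind.

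\begin{lem}
\label{l1}
There is a constant $C_0=C_0(c)$ such that, given $\eps>0$ and $K\ge1$, the following hold with probability tending to one, for some integer $N_0=N_0(\eps,K,c)$.
\begin{enumerate}
\item[(a)] If $\|u\|_0=j\le2k$, then $\{\lambda(cj/k)-\eps\}\|u\|^2\le\|\bar Xu\|^2\le C_0\|u\|^2$.
\item[(b)] Let $h\in\RR^n$ with $\|h\|\le K$. Call $e\in\RR^p$ \emph{bad for $h$} if $\|e\|\le K$, $\|e\|_0=j\le k$ and, for some $\tau\in[0,1]$,
\[ F:=\|\bar Xe\|^2+\tau\|e\|^2-e^{cj/k+\tau}\|\bar Xe-h\|^2>\eps . \]
For every such $h$, any family of bad vectors with disjoint supports has fewer than $N_0$ members.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The operator norm of a given $n\times2k$ submatrix of $X$ exceeds $n^{1/2}+(2k)^{1/2}+t$ with probability at most $e^{-t^2/2}$. With \eqref{eq:count}, this gives the upper bound. For a unit vector $u$ and $0<a<1$, Chernoff's bound gives
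\[ \prob(\|\bar Xu\|^2\le a)\le\exp\{-\tfrac n2(a-1-\log a)\}. \]
For $a=\lambda(cj/k)-\eps/2$, if positive, $a-1-\log a$ exceeds $cj/k$ by a positive amount, uniformly in $j$. A union bound over supports and over a fine net of each sphere proves the lower bound on the nets. The upper bound extends it to the spheres.

(b) Fix $h$, $\tau$, a set $S$ of size $j$, and $e\ne0$ supported in $S$ with $\|e\|\le K$. Let $\omega=\exp(-cj/k-\tau)$. The likelihood ratio of $\nm(h,n^{-1}\omega\|e\|^2I)$ to $\nm(0,n^{-1}\|e\|^2I)$, evaluated at $\bar Xe$, equals
\[ \exp\bigl\{\tfrac n2\bigl(F/\|e\|^2+cj/k\bigr)\bigr\} \]
and has mean one. By Markov's inequality,
\[ \prob(F>\eps/2)\le\exp\bigl[-\tfrac n2\{cj/k+\eps/(2K^2)\}\bigr]. \]
For $e=0$ we have $F\le0$.

On the event in (a), $F$ is Lipschitz in $(e,h,\tau)$ for each $S$, with a constant depending only on $K$ and $c$. So it suffices to rule out $F>\eps/2$ on nets whose mesh depends only on $(\eps,K,c)$. For a fixed $h$, \eqref{eq:count} shows that the above probabilities, summed over $S$ and the nets for $e$ and $\tau$, total at most $\exp\{-n\eps/(5K^2)\}$ for large $n$. Events with disjoint sets $S$ are independent. Hence $N_0$ of them occur with probability at most $\exp\{-N_0n\eps/(5K^2)\}$. The net for $h$ has at most $e^{C'n}$ points, with $C'=C'(\eps,K,c)$, so any $N_0>5K^2C'/\eps$ will do.
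\end{proof}

The second lemma drives both lower bounds. Let $Z$ be an $n\times k'M$ matrix with $k'$ blocks of $M$ columns, where $M\to\infty$ and $2k'\log M/n\to c'\in(0,\infty)$. Define $u_J$ as in Section~\ref{ss:prior}. Fix $V,s>0$ and $g\ge0$, let $\xi\in\RR^n$ satisfy $\|\xi\|^2\le gn$, and put
\[ e_J=V^{1/2}u_J,\qquad w=\frac s{1+s},\qquad\omega=\frac wV,\qquad \mathcal I=\frac{s+g}V-1-\log\omega . \]
We compare two distributions.
\begin{itemize}
\item Under $\prob_0$, $Z$ has independent $\nm(0,1)$ entries, and $Y\sim\nm(0,(1+s)I)$ is independent of $Z$.
\item Under $\prob_1$, $J$ is uniform. Given $J$, we have $Ze_J\sim\nm(-\xi,sI)$, and $Z(I-u_Ju_J^\top)$ is independent of $Ze_J$ and distributed as under $\prob_0$. Finally $Y=\xi+Ze_J+z$, with independent noise $z\sim\nm(0,I)$.
\end{itemize}
Let $\LL$ be the likelihood ratio of $\prob_1$ to $\prob_0$ for the pair $(Z,Y)$. When $\xi=0$, the conditional law of $J$ given $Z$ under $\prob_1$ is the prior \eqref{eq:prior} for the matrix $Z$, with $x=s/V$.

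\begin{lem}
\label{l2}
Suppose that $\omega<1$ and $\mathcal I<c'$. There are $\eta\in(0,1)$ and $\delta>0$ such that the following hold for large $n$, uniformly in $\xi$.
\begin{enumerate}
\item[(a)] $\E_0\LL^{1+\eta}\le\exp(k'M^{-\delta})$.
\item[(b)] For each $\nu\in(0,1)$ there is $a>0$ such that every estimator $\hat e(Z,Y)$ satisfies
\[ \prob_1\{\|\hat e-e_J\|^2\le(1-\nu)V\}\le e^{-an}. \]
\end{enumerate}
\end{lem}

\begin{proof}
Under $\prob_1$, $Y\sim\nm(0,(1+s)I)$ is independent of $J$. Given $(Y,J)$, we have $Zu_J\sim\nm(\mu,\omega I)$ with $\mu=(wY-\xi)/V^{1/2}$. Since $w(1+s)=s$,
\begin{equation}
\label{eq:mu}
n^{-1}\E\|\mu\|^2+\omega\le(s+g)/V .
\end{equation}
Let $r_{\mu,\omega}$ be the density of $\nm(\mu,\omega I)$ with respect to $\nm(0,I)$. Then
\[ \LL=M^{-k'}\sum_{J'}r_{\mu,\omega}(Zu_{J'}). \]
Write $\LL=\sum_T\LL_T$, where $\LL_T$ collects the $J'$ that agree with the true $J$ exactly on the set of blocks $T$. There are at most $M^{k'-|T|}$ such $J'$.

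Fix $T\ne\emptyset$. Put $q=|T|/k'$ and $\omega_q=1-q+q\omega$, and let $U$ be $|T|^{-1/2}$ times the sum of the true columns in the blocks $T$. Given $(Y,J)$, $U\sim\nm(q^{1/2}\mu,\omega_qI)$. For $J'$ as above, $Zu_{J'}=q^{1/2}U+(1-q)^{1/2}U'$, where $U'$ is standard normal and independent of $(Y,J,U)$. By reversibility of the Ornstein--Uhlenbeck kernel, the conditional mean of $r_{\mu,\omega}(Zu_{J'})$ given $(Y,J,U)$ is $r_{q^{1/2}\mu,\omega_q}(U)$. Jensen's inequality and a Gaussian integral give, for $0<\eta<1$,
\begin{align*}
M^{\eta|T|}\,\E_1\LL_T^\eta
&\le\omega_q^{-n\eta/2}\{1+\eta q(1-\omega)\}^{-n/2}\,\E\exp\Bigl[\frac{\eta(1+\eta)q\|\mu\|^2}{2\{1+\eta q(1-\omega)\}}\Bigr]\\
&\le\omega_q^{-n\eta/2}\{1+\eta q(1-\omega)\}^{-n/2}\,\E\exp\{\eta(1+\eta)q\|\mu\|^2/2\}.
\end{align*}
The logarithm of the last line is convex in $q$ and vanishes at $q=0$. By \eqref{eq:mu}, its value at $q=1$ is at most $\frac12n\eta\{\mathcal I+O(\eta)\}$ for small $\eta$. Since $qn=2|T|\log M/\{c'+o(1)\}$ and $\mathcal I<c'$, we can fix $\eta$ and $\delta>0$ so that
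\begin{equation}
\label{eq:LT}
\E_1\LL_T^\eta\le M^{-\delta|T|}.
\end{equation}
This also holds for $T=\emptyset$, by Jensen's inequality. As $t\mapsto t^\eta$ is subadditive, we get $\E_0\LL^{1+\eta}=\E_1\LL^\eta\le(1+M^{-\delta})^{k'}$, which proves (a).

For (b), let $\mathcal N=\sum_{|T|\ge\nu k'/2}\LL_T$. By \eqref{eq:LT},
\[ \E_1\mathcal N^\eta\le2^{k'}M^{-\delta\nu k'/2}\le e^{-2a_1n} \]
for some $a_1>0$. Also $\prob_1(\LL<e^{-a_1n})\le e^{-a_1n}$. Therefore
\[ \E_1(\mathcal N/\LL)\le e^{-a_1n}+\E_1(e^{a_1n}\mathcal N)^\eta\le2e^{-a_1n}. \]
The left side is the probability that two independent posterior draws agree on at least $\nu k'/2$ blocks.

Let $Q(Z,Y)$ be the posterior probability of the ball $\{\|\hat e-e_J\|^2\le(1-\nu)V\}$. On this ball,
\[ 2\ip{\hat e}{e_J}\ge\|\hat e\|^2+\nu V\ge2\|\hat e\|(\nu V)^{1/2},\qquad\hat e\ne0 . \]
So two independent draws from the posterior restricted to the ball have $\E\ip{e_J}{e_{J'}}\ge\nu V$. Now $\ip{e_J}{e_{J'}}/V$ is the fraction of blocks on which they agree, so this fraction is at least $\nu/2$ with probability at least $\nu/2$. It follows that $(\nu/2)\E_1Q^2\le2e^{-a_1n}$, which proves (b).
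\end{proof}

\subsection{Proof of Theorem~\ref{t1}}
\label{p1}

Fix $x\in(x_c,1)$ and $\nu\in(0,1)$. Apply Lemma~\ref{l2} with
\[ k'=k,\quad M=\lfloor p/k\rfloor,\quad\xi=0,\quad g=0,\quad s=(1-x)/x,\quad V=(1-x)/x^2 . \]
Here $\omega=x^2$ and $\mathcal I=x-1-2\log x<c$. We use only the first $kM$ columns of $X$, and still call this matrix $X$.

Let $\pi_Z$ be the law of $e_J$ given $Z$ under $\prob_1$. Given $Z$, the pair $(e_J,Y)$ follows the regression model with design $Z$ and prior $\pi_Z$. Call an estimate \emph{successful} if its squared error is at most $(1-\nu)V$. Let $\mathcal A$ be the set of $Z$ for which no estimator is successful with probability more than $2e^{-an}$ in this model. By Lemma~\ref{l2}(b), applied to the Bayes rule, $\prob_1(\mathcal A)\ge1/2$. By H\"older's inequality,
\[ 1/2\le(\E_0\LL^{1+\eta})^{1/(1+\eta)}\,\prob_0(\mathcal A)^{\eta/(1+\eta)}, \]
so Lemma~\ref{l2}(a) gives $\prob_0(\mathcal A)\ge e^{-o(n)}$.

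The Frobenius distance to $\mathcal A$ is a $1$-Lipschitz function of a standard Gaussian matrix. It is therefore further than $t$ from its median with probability at most $2e^{-t^2/2}$ \citep{ledoux}. Hence the median is $o(n^{1/2})$, and with probability tending to one there is $Z\in\mathcal A$ with $\|X-Z\|_F^2=o(n)$.

Use the prior $\pi_Z$ with the design $X$. For each $J$ and each event $H$, the Cauchy--Schwarz inequality gives
\[ \nm(Xe_J,I)(H)\le\{\nm(Ze_J,I)(H)\}^{1/2}\exp\{\|(X-Z)e_J\|^2/2\}, \]
and the last factor is $e^{o(n)}$. Averaging over $J$, every estimator is successful with probability at most $(2e^{-an})^{1/2}e^{o(n)}\to0$. Thus $R(X)\ge(1-\nu)V-o_P(1)$. Let $\nu\downarrow0$ and $x\downarrow x_c$.

\subsection{Proof of Theorem~\ref{t2}}
\label{p2}

Fix a small $\eps>0$. Below, $C$ and the constants in $O(\cdot)$ depend only on $(c,A,\gamma,\ell)$, and $o(1)$ terms are uniform over priors. Fix a matrix $X$ with the properties in Lemma~\ref{l1}, where $K=K(c)$ is large enough to bound the vectors $e$ and $h$ defined below. We show that $R(X)\le\max G^2+O(\eps^{1/2})$ for large $n$.

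\subsubsection*{Step 1: Reductions}

It suffices to bound the Bayes risk of every finitely supported prior. Indeed, suppose that all these risks are below some $r_0$. The minimax theorem for a finite parameter set then gives, for each finite set of $\beta$'s, an estimator with risk at most $r_0$ on that set. The estimators with risk at most $r_0$ at a given $\beta$ form a closed convex subset of $L^2(\nm(0,I_n);\RR^p)$, which is bounded when $\beta=0$. By weak compactness, one estimator works for all $\beta$.

Fix such a prior, put $\theta=X\beta$, and let
\[ f(t)=\E\|\theta-\E(\theta\mid t^{1/2}\theta+z)\|^2\le n/t . \]
This function is nonincreasing. Let $N=\lceil2/\eps\rceil$, define $\delta$ by $(1+\delta)^N=1+\eps$, and put $t_i=(1+\delta)^{-i}$. For some $1\le i\le N$ we have $f(t_i)-f(t_{i-1})\le\eps n$. Lowering the signal-to-noise ratio to $t_i$ can only increase the Bayes risk. So we may replace $\beta$ by $t_i^{1/2}\beta$, at the cost of a factor $1+\eps$ in the risk, and assume that
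\begin{equation}
\label{eq:flat}
f(1)-f(1+\delta)\le\eps n .
\end{equation}

Let $S$ be the support of $\beta$. Let $\beta^0(Y)$ be a $k$-sparse least squares fit, with support $S^0$. Since $\|Y-X\beta^0\|\le\|z\|$, Lemma~\ref{l1}(a) gives $\|\beta^0-\beta\|\le C\|\bar z\|$, where $\bar z=n^{-1/2}z$. Let $P_S$ be the projection onto the span of the columns in $S$, and define
\[ \mathcal G=\bigl\{\,\bigl|\|\bar z\|^2-1\bigr|\le\eps,\ \ \|P_S\bar z\|\le\eps\,\bigr\}. \]
Since $k=o(n)$, $\prob(\mathcal G)=1-o(1)$. Our estimator will always lie within distance $C$ of $\beta^0$, so $\mathcal G^c$ contributes $o(1)$ to its risk. Write $\prob_*$ and $\E_*$ for probability and expectation conditional on $\mathcal G$. On $\mathcal G$ we have $\|\beta-\beta^0\|\le C$.

\subsubsection*{Step 2: Clusters}

Let $N_1=\lceil N_0/\eps\rceil$ and $\kappa=N_1/\eps^2$. We define labels $W_0,W_1,\ldots$, each a function of $(\beta,Y)$ that refines the previous one. All of them record whether $\mathcal G$ occurs, and they record nothing more on $\mathcal G^c$. On $\mathcal G$, put $A_0=S^0$, $T_0=S\cap A_0$ and, for $i\ge1$,
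\[ A_i=\{j\notin T_{i-1}:\prob_*(j\in S\mid Y,W_{i-1})\ge1/\kappa\},\qquad T_i=T_{i-1}\cup(S\cap A_i). \]
The label $W_i$ records $T_i$ and the values $\beta_j-\beta_j^0$, $j\in T_i$, rounded to multiples of $\eps k^{-1/2}$.

We have $|A_i|\le\kappa k$, and a ball of radius $C$ in at most $k$ dimensions contains at most $(C/\eps)^k$ points of this grid. So, for any fixed $i$, the label $W_i$ takes $e^{o(n)}$ values given $Y$.

The sets $S\cap A_i$, $i\ge0$, are disjoint. Hence $\sum_{i\ge1}\|\beta_{A_i}\|^2\le\|\beta-\beta^0\|^2\le C$, where $\beta_A$ is $\beta$ with the entries outside $A$ set to zero. Choose $1\le i\le\lceil\eps^{-2}\rceil$ with $\E_*\|\beta_{A_i}\|^2\le C\eps^2$, and put $W=W_{i-1}$ and $T=T_{i-1}$. Let $b$ be the recorded approximation to $\beta_T$, and write
\[ \beta=b+e+r,\qquad e=\beta_{(T\cup A_i)^c}. \]
The vector $b$ is a function of $(Y,W)$ and is supported in $T$. The vectors $e$ and $r$ are supported in $S$ and have norm at most $C$. Moreover,
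\begin{equation}
\label{eq:spread}
\|e\|_0\le k-|T|,\qquad\max_j\prob_*(e_j\ne0\mid Y,W)\le1/\kappa,\qquad\E_*\|r\|^2\le C\eps^2 .
\end{equation}

\subsubsection*{Step 3: The label says little about $X\beta$}

Let $Y'=\delta^{1/2}\theta+z'$, with fresh standard normal noise $z'$. The derivative of $I(\theta;t^{1/2}\theta+z)$ in $t$ is $f(t)/2$ \citep{gsv}. Therefore
\begin{align*}
\tfrac\delta2f(1+\delta)\le I(\theta;Y'\mid Y)&\le H(W\mid Y)+I(\theta;Y'\mid Y,W)\\
&\le o(n)+\tfrac\delta2\,\E\|\theta-\E(\theta\mid Y,W)\|^2 .
\end{align*}
With \eqref{eq:flat}, this gives $\E\|\E(\theta\mid Y,W)-\E(\theta\mid Y)\|^2\le\eps n+o(n)$. The bound remains true if $\E(\theta\mid Y)$ is replaced by $\E(\theta\mid Y,1_{\mathcal G})$, since $W$ determines $1_{\mathcal G}$. Define
\[ \chi=\bar X\beta-\E_*(\bar X\beta\mid Y),\qquad\zeta=\E_*(\bar z\mid Y),\qquad w=\E_*(\|\chi\|^2\mid Y), \]
so that $\bar z=\zeta-\chi$ on $\mathcal G$, and let
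\[ \rho=\eps+\|\E_*(\chi\mid Y,W)\|+\E_*(\|r\|\mid Y,W). \]
We have shown that $\E_*\rho\le C\eps^{1/2}$ for large $n$.

\subsubsection*{Step 4: An inequality for each cluster}

In this step $\E_W$ denotes $\E_*(\cdot\mid Y,W)$. Put
\[ c_W=c|T|/k,\qquad V_W=\E_W\|e\|^2,\qquad h=\E_*(\bar X\beta\mid Y)-\bar Xb . \]
Then $\bar Xe=h+\chi-\bar Xr$. The vectors $\chi$, $\zeta$ and $h$ have norm at most $C$.

Expanding $\|\zeta-\chi\|^2=1+O(\eps)$ gives $\|\zeta\|^2=1-w+O(\eps)$ and $\E_W\|\chi\|^2=w+O(\rho)$. Consequently,
\begin{equation}
\label{eq:norms}
\E_W\|\bar Xe\|^2=\|h\|^2+w+O(\rho),\qquad\E_W\|\bar Xe-h\|^2=w+O(\rho).
\end{equation}
Since $e$ is supported in $S$, we have $\ip{\bar Xe}{\bar z}=O(\eps)$ on $\mathcal G$. Taking the expectation of $\ip{h+\chi-\bar Xr}{\zeta-\chi}$ yields
\begin{equation}
\label{eq:hz}
\ip h\zeta=w+O(\rho).
\end{equation}

Now draw $N_1$ independent copies of $e$ given $(Y,W)$. In each copy, set to zero the coordinates that are used by another copy. By \eqref{eq:spread}, the expected squared norm removed from a copy is at most $CN_1/\kappa=C\eps^2$. The trimmed copies are exchangeable and have disjoint supports. By Lemma~\ref{l1}(b), each is bad for $h$ with probability at most $N_0/N_1\le\eps$. Their supports have size at most $k-|T|$, and the function $F$ in that lemma is bounded, Lipschitz, and decreasing in $j$. Hence, for each $\tau\in[0,1]$,
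\[ \E_W\|\bar Xe\|^2+\tau V_W\le e^{c-c_W+\tau}\,\E_W\|\bar Xe-h\|^2+O(\eps). \]
Let $\alpha$ be a function of $Y$ with $|\alpha|\le C$, and put $v=h-\alpha\zeta$. By \eqref{eq:hz},
\[ \|v\|^2=\|h\|^2-2\alpha w+\alpha^2(1-w)+O(\rho). \]
Combining the last two displays with \eqref{eq:norms}, we obtain
\begin{equation}
\label{eq:key}
\tau V_W+\|v\|^2\le we^{c-c_W+\tau}-(1+2\alpha)w+\alpha^2(1-w)+O(\rho).
\end{equation}

\subsubsection*{Step 5: Combining the clusters}

In this step $\E_Y$ denotes $\E_*(\cdot\mid Y)$. Take $\hat\beta=\E_Yb$, or $\hat\beta=\beta^0$ if $\prob(\mathcal G\mid Y)=0$. This estimator is within distance $C$ of $\beta^0$. By \eqref{eq:spread} and the Cauchy--Schwarz inequality, $\|\E_We\|^2\le C/\kappa$. Thus
\[ \E_Y\|\hat\beta-\beta\|^2=\E_YV_W+\tfrac12\E_Y\|b-b'\|^2+O(\E_Y\rho), \]
where a prime denotes an independent copy given $Y$.

Let $\psi=e^{\gamma c_W}$ and $m=\E_Y\psi\in[1,e^{\gamma c}]$. We have $\bar X(b-b')=v'-v$, $\|b-b'\|\le C$ and $\|b-b'\|_0\le|T|+|T'|$. Since $1/\lambda(c_W+c_{W'})\le A\psi\psi'$, Lemma~\ref{l1}(a) gives
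\begin{align*}
\tfrac12\E_Y\|b-b'\|^2&\le\tfrac A2\,\E_Y\{\psi\psi'\|v-v'\|^2\}+O(\eps)\\
&=Am\,\E_Y(\psi\|v\|^2)-A\|\E_Y(\psi v)\|^2+O(\eps).
\end{align*}
Put $B=B(m)\ge Am$ and $\tau=1/(B\psi)\le1/B\le1$. Then
\[ \E_Y\|\hat\beta-\beta\|^2\le\E_Y\{B\psi(\tau V_W+\|v\|^2)\}+O(\E_Y\rho). \]
By Jensen's inequality,
\[ \E_Y(B\psi e^{c-c_W+\tau})\le Be^{c+1/B}\,\E_Y\psi^{1-1/\gamma}\le P:=Be^{c+1/B}m^{1-1/\gamma}. \]
Let $Q=Bm$, and choose $\alpha=(P/Q)^{1/2}-1$, so that $P=Q(1+\alpha)^2$. By \eqref{eq:key},
\begin{align*}
\E_Y\|\hat\beta-\beta\|^2&\le wQ(1+\alpha)^2-Q(1+2\alpha)w+Q\alpha^2(1-w)+O(\E_Y\rho)\\
&=Q\alpha^2+O(\E_Y\rho).
\end{align*}
The unknown $w$ has cancelled, and $Q\alpha^2=(P^{1/2}-Q^{1/2})^2=G(m)^2$. Averaging over $Y$ and letting $\eps\downarrow0$ completes the proof.

\subsection{Proof of Theorem~\ref{t3}}
\label{p3}

In view of Theorem~\ref{t1}, only the upper bound is needed. The function $\frac32(1-\lambda)+\frac12\log\lambda$ is largest at $\lambda=1/3$. This shows that $1/\lambda(t)\le Ae^{3t/2}$, with $A=e/\sqrt3\in(1.56,1.57)$.

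Apply Theorem~\ref{t2} with this $A$, $\gamma=3/2$ and $\ell=1/(1-x)$, where $x=x_c$. For $c\le1$ we have $x>0.46$, so $\ell>A$. We claim that $G$ is decreasing on $[1,\infty)$.

For $1\le m\le\ell/A$ we have $B=\ell$ and $e^{(c+1/B)/2}=1/x$, by \eqref{eq:D}. So
\[ G(m)=\ell^{1/2}(m^{1/6}/x-m^{1/2}), \]
which is decreasing because $x>1/3$.

For $m\ge\ell/A$, put $u=1/(2Am)\le1/(2A)$. Then $G(m)=A^{1/2}(e^{c/2+u}m^{2/3}-m)$, and
\[ A^{-1/2}G'(m)=e^{c/2+u}(2Au)^{1/3}(\tfrac23-u)-1 . \]
The function $u^{1/3}(\frac23-u)$ is largest at $u=1/6$. So the first term is at most
\[ e^{1/2+1/(2A)}\cdot\tfrac12(A/3)^{1/3}<2.28\times0.41<1 . \]
This proves the claim. As $G>0$ on the relevant interval, the maximum in Theorem~\ref{t2} is $G(1)^2=\ell(1/x-1)^2=D(c)$.

\subsection{Proof of Theorem~\ref{t4}}
\label{p4}

\subsubsection*{Part 1: The lower bound}

Put
\[ s=\frac{1+l}{1-l},\qquad V=s(1+s),\qquad g=s . \]
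For these values, $\omega=(1+s)^{-2}<1$ and $\mathcal I=2\log\{2/(1-l)\}-l$. The condition on $l$ says that $c>\mathcal I+(l-1-\log l)/2$. So we can write $k=k_1+k_2$, with $k_i/k\to a_i>0$, such that
\[ 2a_1c>l-1-\log l,\qquad a_2c>\mathcal I . \]
Split the columns of $X$ into two halves, $X_1$ and $X_2$. We apply Lemma~\ref{l2} to each half, with $M$ as large as that half permits. Under Assumption~\ref{a2}, $k'M^{-\delta}\to0$, so part (a) gives $\E_0\LL^{1+\eta}\to1$. Since $\E_0\LL=1$ and $t^{1+\eta}$ is strictly convex, the laws of $(Z,Y)$ under $\prob_0$ and $\prob_1$ then have total variation distance $o(1)$.

First apply the lemma to $X_1$, with $k'=2k_1$, $\xi=0$, $g=0$, and auxiliary parameters $(s^\circ,V^\circ)$. Choose these so that $l^\circ=s^\circ/V^\circ$ is slightly below $l$ and $s^\circ$ is small. The condition of the lemma becomes
\[ l^\circ-1-\log l^\circ+\log(1+s^\circ)<2a_1c, \]
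which holds for such a choice. Under $\prob_1$, $n^{-1}\|Zu_J\|^2\to l^\circ$ in probability. Hence, with probability tending to one, $X_1$ admits a $2k_1$-sparse vector $d$ with
\[ \|d\|^2=s/l,\qquad\|X_1d\|^2\le sn . \]
Split the support of $d$ into two equal parts. Let $b_+$ equal $2d$ on the first part and $b_-$ equal $-2d$ on the second, with zeros elsewhere. Each is $k_1$-sparse, and $b_\pm=b_0\pm d$, where $b_0=(b_++b_-)/2$.

Condition on such an $X_1$, and apply the lemma to $X_2$ twice, with $k'=k_2$, the parameters $(s,V,g)$ above, and $\xi=\pm X_1d$. Let $\pi_\pm$ be the conditional law of the $k$-sparse vector $\beta=(b_\pm,e_J)$ given $Z=X_2$ under the corresponding $\prob_1$. With this $\beta$,
\[ Y-X_1b_0=\pm X_1d+X_2e_J+z, \]
which is the response in the lemma. Both versions of $\prob_1$ are within $o(1)$ of the same $\prob_0$ on $(Z,Y)$. In particular, giving $X_2$ its actual Gaussian law changes the joint law of $(X_2,J,Y)$ by $o(1)$ in total variation. By Markov's inequality, the following therefore hold for all $X$ outside a set of probability $o(1)$.
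\begin{enumerate}
\item[(i)] The marginal laws of $Y$ under $\pi_+$ and $\pi_-$ are within $o(1)$ in total variation.
\item[(ii)] Under either prior, every estimator of the second half of $\beta$ has squared error above $(1-\nu)V$ with probability $1-o(1)$.
\end{enumerate}
For every vector $\hat b$,
\[ \min\{\|\hat b-b_+\|^2,4\|d\|^2\}+\min\{\|\hat b-b_-\|^2,4\|d\|^2\}\ge2\|d\|^2 . \]
So, by (i), the first half of $\beta$ contributes at least $\|d\|^2-o(1)$ to the Bayes risk under $(\pi_++\pi_-)/2$. By (ii), the second half contributes at least $(1-\nu)V-o(1)$. Letting $\nu\downarrow0$,
\[ R(X)\ge s(1+s)+s/l-o_P(1)=\frac{(1+l)^2}{l(1-l)^2}-o_P(1). \]

\subsubsection*{Part 2: The limit $c\to\infty$}

Fix $\eps'>0$. For large $c$, the value $l=16(1+\eps')e^{-2c-1}$ satisfies the condition of Part~1. It gives a lower bound asymptotic to $e^{2c+1}/\{16(1+\eps')\}$.

For the upper bound, note that $-\log\lambda(t)=t+1-\lambda(t)\le t+1$. So Theorem~\ref{t2} applies with $A=e$ and $\gamma=\ell=1$, and
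\[ G(m)=e^{1/2}\{e^{c/2+1/(2em)}m^{1/2}-m\}. \]
For $m\le e^{c/2}$ we have $G(m)=O(e^{3c/4})$. For $m>e^{c/2}$, the inequality $am^{1/2}-m\le a^2/4$ gives $G(m)\le\{1+o(1)\}e^{c+1/2}/4$ as $c\to\infty$. Hence $\max G^2\le\{1+o(1)\}e^{2c+1}/16$, which completes the proof.

\end{document}
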